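\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathscr H}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dG}{d\Gamma}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{\textbf{On the long-time dynamics of strongly coupled polarons}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the evolution of Pekar's product state under the three-dimensional Fr\"ohlich Hamiltonian at large coupling $\alpha$. In strong-coupling units, norm approximations of this evolution have been available up to times of order $\alpha^2\log\alpha$. We give an explicit approximation that is accurate for all times $t=o(\alpha^4)$, and a simpler one with error $O(\alpha^{-1}+|t|\alpha^{-3})$. In both, the polaron moves as a free particle with the Landau--Pekar mass. It follows that the electron spreads ballistically on the time scale $\alpha^3$, and that on this scale every approximation by product states fails. A key step is a proof that all internal frequencies of the polaron exceed one half of the phonon frequency.
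\end{abstract}

\section{Introduction}

In strong-coupling units, Fr\"ohlich's Hamiltonian for an electron in a polar crystal reads
\begin{equation}\label{ham}
  H=p^2+\alpha^{-2}N+\alpha^{-1}\phi(G),\qquad G_x(k)=v(k)e^{-ikx},\qquad v(k)=\frac1{2\pi|k|}.
\end{equation}
It acts in $\HH=L^2(\R^3)\otimes\FF$, where $\FF$ is the symmetric Fock space over $\hh=L^2(\R^3,dk)$, with vacuum $\Omega$ and number operator $N$. Here $p=-i\nabla_x$, $\phi(g)=a(g)+a^*(g)$, and $\alpha\ge1$ is the coupling constant. The total momentum $P=p+P_f$, with $P_f=\dG(k)$, is conserved.

Among product states, the energy is minimized by
$$
  u_0=\ph_0\otimes W(\alpha f)^*\Omega,\qquad f=v\,\widehat{\ph_0^2},\qquad W(g)=e^{a^*(g)-a(g)},
$$
where $\ph_0$ is the positive radial minimizer of the Pekar functional
$$
  \int|\nabla\ph|^2\,dx-\frac12\iint\frac{|\ph(x)|^2|\ph(y)|^2}{|x-y|}\,dxdy,\qquad\|\ph\|=1,
$$
see \cite{Lieb}. The minimum is denoted by $E_P$. We ask for how long the evolution of $u_0$ can be described explicitly when $\alpha$ is large.

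The first results on the strong-coupling dynamics, by Frank and Schlein \cite{FS} and by Frank and Gang \cite{FG}, cover times $t=o(\alpha)$. Griesemer \cite{Gri} reached $t=o(\alpha^2)$ by proving that
\begin{equation}\label{in:Gri}
  \|e^{-iHt}u_0-e^{-iE_Pt}u_0\|^2\le C|t|/\alpha^2 .
\end{equation}
Mitrouskas \cite{Mit} let the phonon fluctuations evolve with a quadratic Hamiltonian and obtained a norm approximation with error $C\alpha^{-1}e^{c|t|/\alpha^2}$. This is useful up to a small multiple of $\alpha^2\log\alpha$, and it is the best result for $u_0$ known to us. Non-stationary solutions of the Landau--Pekar equations are treated in \cite{LRSS} for $t=o(\alpha^2)$ and in \cite{LMRSS} for $t=O(\alpha^2)$. In all these results the electron is described by a pure state. On the spectral side, the prediction of Landau and Pekar \cite{LP} that the polaron has the asymptotic mass $m\alpha^4$, where
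\begin{equation}\label{mass}
  m=\frac23\,\big\||k|f\big\|^2=\frac{4\pi}3\int\ph_0^4\,dx,
\end{equation}
has been confirmed in \cite{MMS,BS,Br}.

In this paper we go beyond the scale $\alpha^2$ by two powers of $\alpha$, and we find that the mass \eqref{mass} governs the dynamics on the longer scales. Our first result is that, for all $t\in\R$ and $\alpha\ge1$,
\begin{equation}\label{in:one}
  \Big\|e^{-iHt}u_0-e^{-it\left(E_P+\frac{P^2}{2m\alpha^4}\right)}\big(\ph_0\otimes W(\alpha f)^*e^{-itB/\alpha^2}\Omega\big)\Big\|
  \le C\Big(\frac1\alpha+\frac{|t|}{\alpha^3}\Big),
\end{equation}
where $B$ is an $\alpha$-independent quadratic Hamiltonian for the internal vibrations of the polaron. Including a Doppler shift of the frequencies in $B$ leads to an explicit state $u_t$, defined in \eqref{def-ut}, for which we prove our main result:
\begin{equation}\label{in:two}
  \lim_{\alpha\to\infty}\ \sup_{|t|\le T_\alpha}\|e^{-iHt}u_0-u_t\|=0\qquad\text{whenever } T_\alpha=o(\alpha^4).
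\end{equation}
In the same range of times, the reduced density matrix of the electron is
\begin{equation}\label{in:three}
  \gamma_t=\Big(\frac m\pi\Big)^{3/2}\int\big|\ph_0(\cdot-ty/\alpha^3)\big\rangle\big\langle\ph_0(\cdot-ty/\alpha^3)\big|\,e^{-my^2}\,dy+o(1)
\end{equation}
in trace norm. Within this range the electron therefore stays in the state $\ph_0$ if and only if $t=o(\alpha^3)$, and afterwards $e^{-iHt}u_0$ is not close to any product state. We obtain no rate in \eqref{in:two} and \eqref{in:three}. Unlike \eqref{in:Gri}, our results are restricted to three space dimensions.

There are two main ingredients. The first is to study $H-P^2/(2m\alpha^4)$ in place of $H$. The quadratic approximation of this operator leaves the translation modes at rest, so that fluctuations remain bounded for all times. The second is that the internal frequencies lie in $(1/2,1)$. No frequency is then the sum of two others, and the cubic terms that limit \eqref{in:one} can be removed, except for the Doppler shift. That these frequencies are positive follows from Lenzmann's nondegeneracy theorem \cite{Len}; the bound $1/2$ appears to be new.

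Several of our tools come from elsewhere. Subtracting a collective kinetic energy is a familiar device in nuclear physics \cite{Lip}. Our elimination of the electron is a stationary version of the integrations by parts in \cite{Gri,Mit}; a related two-step expansion, for eigenvalues of the confined polaron, is in \cite{BM}. Up to a constant, the operator $B$ and its diagonalization are those of \cite{MMS,MS}, and $u_t$ is built from states of fixed total momentum similar to the trial states used there. An error growing linearly in time, as in \eqref{in:one}, was recently obtained in \cite{BBM} for a mean-field Bose gas, where there are no translation modes.

Section~\ref{sec:modes} contains the bound on the frequencies, and Section~\ref{sec:eff} defines the effective dynamics. Estimates \eqref{in:one} and \eqref{in:two} are proved in Section~\ref{sec:acc}. In Section~\ref{sec:gen} we allow for more general initial states and prove \eqref{in:three}. Operator bounds are collected in the appendix.

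We write $\hat\chi(k)=\int e^{-ikx}\chi(x)\,dx$, $\jap p=(1+p^2)^{1/2}$, $\eps=1/\alpha$ and $W=W(\alpha f)$. Constants never depend on $\alpha$ or $t$.

\section{The normal modes of the polaron}\label{sec:modes}

We use the following known facts \cite{GW,Gri}. The operator $H$ is defined by \eqref{ham} as a quadratic form on the form domain of $p^2+N$. It commutes with the translations $e^{iyP}$, and $H\ge\frac12p^2-C$ for $\alpha\ge1$. Let
$$
  V=-|\cdot|^{-1}*\ph_0^2,\qquad\lambda=E_P-\|f\|^2,\qquad h=p^2+V-\lambda .
$$
Then $h\ge0$, and $0$ is a simple isolated eigenvalue of $h$ with eigenvector $\ph_0$. By elliptic regularity and the exponential decay of bound states, $\ph_0$ is a Schwartz function and all derivatives of $V$ are bounded. We set $P_{\ph_0}=|\ph_0\rangle\langle\ph_0|$ and $R=h^{-1}(1-P_{\ph_0})$. In the sense of forms,
\begin{equation}\label{shifted}
  \tilde H:=W(H-E_P)W^*=h+\eps\Phi+\eps^2N,\qquad\Phi=\phi(G)-\phi(f).
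\end{equation}
As in \cite{FS}, the ultraviolet singularity is controlled by
\begin{equation}\label{Cv}
  C_v:=\sup_{q\in\R^3}\int\frac{v(k)^2}{1+(q-k)^2}\,dk<\infty .
\end{equation}

A field $g\in\hh$ produces the potential $w_g(x)=\int v(k)e^{ikx}g(k)\,dk$. It belongs to $L^6$ and satisfies $\|\nabla w_g\|^2=2\pi\|g\|^2$. For example, $w_f=-V/2$. Define $A:\hh\to L^2(\R^3)$ and $K:\hh\to\hh$ by
$$
  Ag=w_g\ph_0,\qquad K=4A^*RA .
$$
Then $A^*\chi=v\,\widehat{\ph_0\chi}$, and $X:=2AA^*$ has the kernel $\ph_0(x)|x-y|^{-1}\ph_0(y)$. The operator $1-K$ is the Hessian of the Pekar energy as a function of the field. Much of the next lemma can be found in \cite{MMS,MS}.

\begin{lemma}\label{lm:K}
The operator $K$ is positive, injective and of trace class, and $k^2K$ is Hilbert--Schmidt. The map $y\mapsto e^{iyk}Ke^{-iyk}$ is smooth in Hilbert--Schmidt norm. Every eigenvector $g$ of $K$ satisfies $\jap k^ng\in\hh$ for all $n$, and $K(k_jf)=k_jf$ for $j=1,2,3$.
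\end{lemma}

\begin{proof}
By \eqref{Cv}, $\|\jap p^{-1}A\|_{\rm HS}^2\le C_v\|\ph_0\|^2$. The operators $\jap pR\jap p$ and $k^2A^*\jap p^{-1}$ are bounded. Hence $K$ is of trace class and $k^2K$ is Hilbert--Schmidt. If $Kg=0$, then $w_g$ is constant, and so $g=0$.

Conjugation by $e^{iyk}$ replaces $\ph_0$ and $V$ by $\ph_0(\cdot+y)$ and $V(\cdot+y)$ in the definition of $K$. After this replacement $\jap p^{-1}A$ is smooth in $y$ in Hilbert--Schmidt norm, and $R=(h+P_{\ph_0})^{-1}-P_{\ph_0}$ is smooth as an operator from $H^{-1}$ to $H^1$.

If $\jap k^ng\in\hh$, then $Ag\in H^{n+1}$, $RAg\in H^{n+3}$ and $\jap k^{n+4}Kg\in\hh$. This gives the claim on eigenvectors. Finally, $A(ik_jf)=-\frac12(\partial_jV)\ph_0=\frac12h\,\partial_j\ph_0$, and therefore $K(ik_jf)=2A^*\partial_j\ph_0=ik_jf$.
\end{proof}

The following proposition is responsible for the step from $\alpha^3$ to $\alpha^4$. As in \cite{Len}, the proof uses spherical harmonics, Newton's theorem and the generator of dilations. We combine them with the ground-state representation, which also enters the recent nondegeneracy proof in \cite{FLZ}, and with a Schur test.

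\begin{prop}\label{gap}
The eigenvalue $1$ of $K$ has multiplicity three. All other eigenvalues are strictly smaller than $3/4$.
\end{prop}

\begin{proof}
The nonzero eigenvalues of $K$ agree, with multiplicities, with those of the compact and rotation-invariant operator $2R^{1/2}XR^{1/2}$. They are thus the min-max values of
\begin{equation}\label{quot}
  \frac{2\sprod\chi{X\chi}}{\sprod\chi{h\chi}},\qquad\chi\in H^1(\R^3)\setminus\{0\},\quad\chi\perp\ph_0,
\end{equation}
and each angular momentum $\ell$ may be considered separately.

\emph{The case $\ell=0$.} Let $\sigma(r)=4\pi r^2\ph_0(r)^2$ and $M(r)=\int_0^r\sigma$. Let $\GG$ be the integral operator on $(0,\infty)$ with the positive symmetric kernel
$$
  \GG(r,s)=M(\min\{r,s\})\,\big(1-M(\max\{r,s\})\big).
$$
For a real, locally absolutely continuous $\beta\in L^1(\sigma\,dr)$ with mean $\bar\beta=\int\sigma\beta$, put
$$
  q_\beta(r):=\int_r^\infty\sigma\,(\beta-\bar\beta)=\iint_{s_1<r<s_2}\sigma(s_1)\sigma(s_2)\big(\beta(s_2)-\beta(s_1)\big)\,ds_1ds_2 .
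$$
By Tonelli's theorem, $|q_\beta|\le\GG|\beta'|$, and $q_\beta=\GG\beta'$ if $\beta'\ge0$. We apply this to
$$
  \beta_1=-2r\ph_0'/\ph_0,\qquad\beta_2=4(V-\lambda)+2rV'.
$$
Newton's theorem gives $V'=M/r^2$, so $\beta_2'=2(M+r\sigma)/r^2>0$. Applying $r\partial_r$ to $h\ph_0=0$ gives $h(\beta_1\ph_0)=\beta_2\ph_0$, that is, $-(\sigma\beta_1')'=\sigma\beta_2$. Since $\ph_0$ is a Schwartz function, $\sigma\beta_1'$ vanishes at $0$ and at $\infty$. Hence $\bar\beta_2=0$ and
\begin{equation}\label{G2}
  \GG\beta_2'=\sigma\beta_1'.
\end{equation}
In particular $\beta_1'>0$, and $\beta_1>0$ because $\beta_1(0)=0$. Next, $(r\sigma)'=\sigma(3-\beta_1)$. Hence $\bar\beta_1=3$ and
\begin{equation}\label{G1}
  \GG\beta_1'=r\sigma .
\end{equation}
The same identity shows that $3M-r\sigma=\int_0^r\sigma\beta_1>0$, and therefore
\begin{equation}\label{G3}
  \beta_2'>\frac83\,\frac\sigma r .
\end{equation}

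Now let $\chi=\beta\ph_0\neq0$ be real, radial and orthogonal to $\ph_0$. Then $\bar\beta=0$ and $\sprod\chi{h\chi}=\int\sigma\beta'^2$. By Newton's theorem, $\sprod\chi{X\chi}=\int r^{-2}q_\beta^2$. The Cauchy--Schwarz inequality gives $q_\beta^2\le(\GG\beta_1')\,\GG(\beta'^2/\beta_1')$. Using \eqref{G1}, \eqref{G3} and \eqref{G2}, in this order, we find
\begin{equation}\label{radial}
  \sprod\chi{X\chi}\le\int\frac\sigma r\,\GG\Big(\frac{\beta'^2}{\beta_1'}\Big)
  <\frac38\int\beta_2'\,\GG\Big(\frac{\beta'^2}{\beta_1'}\Big)=\frac38\int\sigma\beta'^2=\frac38\sprod\chi{h\chi}.
\end{equation}

\emph{The case $\ell=1$.} On the radial profiles in $L^2(r^2dr)$ belonging to a fixed spherical harmonic of degree $\ell$, the operators $h$ and $X$ act as
$$
  h_\ell=h_0+\frac{\ell(\ell+1)}{r^2},\qquad X_\ell=4\pi\ph_0\Big(-\Delta_r+\frac{\ell(\ell+1)}{r^2}\Big)^{-1}\ph_0 .
$$
Thus $h_1\ge h_0$ and $X_1\le X_0$. Every two-dimensional space of profiles contains a nonzero profile orthogonal to $\ph_0$, and for it the quotient \eqref{quot} is below $3/4$ by \eqref{radial}. So each of the three harmonics carries at most one eigenvalue $\ge3/4$. By Lemma~\ref{lm:K} this eigenvalue is $1$. In particular, $2X_1\le h_1$.

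\emph{The case $\ell\ge2$.} The kernel of $X_\ell$ is
$$
  \frac{4\pi}{2\ell+1}\,\ph_0(r)\,\frac{\min\{r,s\}^\ell}{\max\{r,s\}^{\ell+1}}\,\ph_0(s),
$$
which is at most $3/5$ times the kernel of $X_1$. Hence
$2\sprod\chi{X_\ell\chi}\le\frac65\sprod{|\chi|}{X_1|\chi|}\le\frac35\sprod{|\chi|}{h_1|\chi|}\le\frac35\sprod\chi{h_\ell\chi}$.
\end{proof}

Since $K$ commutes with the conjugation $g\mapsto\overline{g(-\,\cdot)}$, there is an orthonormal basis $(e_j)_{j\ge1}$ of $\hh$ with $\overline{e_j(-k)}=e_j(k)$ and $Ke_j=\mu_je_j$, where $\mu_j\searrow0$. We take $e_j=i\sqrt{2/m}\,k_jf$ for $j\le3$; these are the translation modes. The \emph{frequencies} are the eigenvalues $\omega_j$ of $\omega=(1-K)^{1/2}$. We have shown that
\begin{equation}\label{freq}
  \omega_1=\omega_2=\omega_3=0,\qquad\tfrac12<\omega_4\le\omega_5\le\dots<1,\qquad\omega_j\to1 .
\end{equation}
Let $\pi_n$ be the projection onto the span of $e_1,\dots,e_n$. Whenever $n$ denotes such a cutoff, it is understood that $\mu_n>\mu_{n+1}$.

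\section{The effective dynamics}\label{sec:eff}

The Weyl operator $W$ transforms the total momentum according to
\begin{equation}\label{def-Pi}
  \Pi:=\eps\,WPW^*=\Pi_0+\eps P,\qquad\Pi_0=-\phi(kf).
\end{equation}
The components $\Pi_{0,j}=\sqrt{m/2}\,\phi(ie_j)$ commute and involve only the translation modes. With $a_j=a(e_j)$ and $\phi_j=\phi(e_j)$ we define
\begin{equation}\label{def-B}
  B=N-\frac14\sum_{j\ge1}\mu_j\phi_j^2-\frac{\Pi_0^2}{2m}.
\end{equation}
Without the last term this is the generator used in \cite{Mit}. Because $a_j^*a_j=\frac14(\phi_j^2+\phi(ie_j)^2)-\frac12$, each translation mode contributes only the constant $-\frac12$ to $B$. The other modes are diagonalized by
$$
  U=\exp\Big(\frac12\sum_{j\ge4}\theta_j\big(a_j^{*2}-a_j^2\big)\Big),\qquad\theta_j=-\tfrac12\log\omega_j .
$$
Indeed, $U^*a_jU=a_j\cosh\theta_j+a_j^*\sinh\theta_j$ for $j\ge4$, and so
$$
  B=E_B+U\dG(\omega)U^*,\qquad E_B=\tfrac12\Tr(\omega-1).
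$$
The right-hand side defines $B$ as a self-adjoint operator. We write $U_n$ for the operator $U$ with the sum restricted to $j\le n$. Both $U$ and $U_n$ commute with $\Pi_0$.

Let $\bar k$ be the part of the phonon momentum that commutes with $K$:
$$
  \bar k=\sum_{a,b:\ \mu_a=\mu_b}k_{ab}\,|e_a\rangle\langle e_b|,\qquad k_{ab}=\sprod{e_a}{ke_b}=-k_{ba}.
$$
Its components are direct sums of finite Hermitian matrices. By parity, $k_{ab}=0$ for $a,b\le3$. For $Q\in\R^3$ we define the Doppler-shifted Hamiltonian
$$
  B(Q)=E_B+U\dG\Big(\omega-\frac{Q\cdot\bar k}{m\alpha^2}\Big)U^* .
$$

To make $Q$ the total momentum, we identify $\HH$ with $L^2(\R^3,(2\pi)^{-3}dQ;\FF)$ by the Lee--Low--Pines transformation $\psi\mapsto\int e^{-ix(Q-P_f)}\psi(x)\,dx$. It turns $P$ into multiplication by $Q$, and $\chi\otimes\eta$ into $\hat\chi(Q-P_f)\eta$. For continuous $Z:\R^3\to\FF$ let
$$
  (JZ)(Q)=\hat\ph_0(Q-P_f)\,W^*Z(Q).
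$$
If $Z(Q)=F(Q)\eta$ with a bounded scalar function $F$, then
\begin{equation}\label{J-simple}
  JZ=F(P)(\ph_0\otimes W^*\eta).
\end{equation}
Our approximation to $e^{-iHt}u_0$ is
\begin{equation}\label{def-ut}
  \boxed{\,u_t=e^{-itH_{\rm free}}\,J\big(e^{-itB(\cdot)/\alpha^2}\Omega\big),\qquad H_{\rm free}=E_P+\frac{P^2}{2m\alpha^4}.\,}
\end{equation}
It belongs to $\HH$ by Lemmas~\ref{lm:U} and \ref{lm:J}.

\medskip\noindent
\emph{Remark.} The operator $K$ commutes with $k\mapsto-k$. So $\bar k=0$ unless some eigenspace of $K$ contains both even and odd functions. If there is no such accidental degeneracy, $u_t$ is exactly the state appearing in \eqref{in:one}. We do not know whether this is the case, and we do not assume it.

\section{Accuracy of the effective dynamics}\label{sec:acc}

Since $\tilde H$ and $\Pi$ commute, their joint functional calculus defines the self-adjoint operator
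$$
  L=\tilde H-\frac{\eps^2}{2m}\Pi^2,\qquad\text{and}\qquad e^{-iHt}=e^{-itH_{\rm free}}\,W^*e^{-iLt}W.
$$
Our task is to construct approximate solutions of $i\dot\psi=L\psi$.

For $j=0,1,\dots$, let $\DD_j\subset\FF$ and $\EE_j^\pm\subset H^{\pm1}(\R^3)\otimes\FF$ be the Fr\'echet spaces defined by the norms
$$
  \|(N+1)^n\jap{P_f}^j\eta\|\qquad\text{and}\qquad\|(N+1)^n\jap P^j\jap p^{\pm1}\psi\|,\qquad n=0,1,\dots,
$$
respectively, and let $\DD_\infty=\bigcap_j\DD_j$. By Lemma~\ref{lm:maps}, $\Phi$ maps $\EE_j^+$ to $\EE_j^-$ and $R$ maps $\EE_j^-$ back to $\EE_j^+$. That lemma justifies all compositions below. For $\psi\in\EE_2^+$ we understand $L\psi\in\EE_0^-$ in the form sense. By \eqref{shifted} and \eqref{def-Pi},
$$
  L\psi=(h+\eps\Phi+\eps^2L_2+\eps^3L_3+\eps^4L_4)\psi,
$$
where
$$
  L_2=N-\frac{\Pi_0^2}{2m},\qquad L_3=-\frac{\Pi_0\cdot P+P\cdot\Pi_0}{2m},\qquad L_4=-\frac{P^2}{2m}.
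$$
To eliminate the electron we set $S_0\eta=\ph_0\otimes\eta$ and
\begin{gather*}
  S_1=-R\Phi S_0,\qquad S_2=-R\Phi S_1,\qquad S_3=-R(\Phi S_2+L_2S_1+L_3S_0-S_1B),\\
  S'=S_0+\eps S_1+\eps^2S_2,\qquad S=S'+\eps^3S_3 .
\end{gather*}
The cubic correction to $B$ is
\begin{equation}\label{def-B1}
  B_1=S_0^*(\Phi S_2+L_3S_0)=S_0^*\Phi R\Phi R\Phi S_0-\frac{\Pi_0\cdot P_f+P_f\cdot\Pi_0}{2m},
\end{equation}
where we used $\sprod{\ph_0}{p\ph_0}=0$. The maps $S_0,S_1,S_2:\DD_j\to\EE_j^+$, $S_3:\DD_{j+1}\to\EE_j^+$ and $B_1:\DD_{j+1}\to\DD_j$ are continuous and independent of $\alpha$. We write $O_-(\eps^n)$ for a vector $r$ with $\|\jap p^{-1}r\|\le C\eps^n$, and $O(\eps^n)$ if $\|r\|\le C\eps^n$.

\begin{lemma}\label{lm:BO}
Uniformly for $\eta$ in bounded subsets of $\DD_2$ and of $\DD_3$, respectively,
\begin{align}
  LS'\eta&=\eps^2S'B\eta+O_-(\eps^3),\label{BO2}\\
  LS\eta&=\eps^2S(B+\eps B_1)\eta+O_-(\eps^4).\label{BO3}
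\end{align}
\end{lemma}

\begin{proof}
Both sides are polynomials in $\eps$ whose coefficients are continuous maps into $\EE_0^-$, so it suffices to compare coefficients. We have $hS_0=0$, $hR=1-S_0S_0^*$ and $S_0^*\Phi S_0=0$. By Lemma~\ref{lm:maps}(b), $B=L_2-S_0^*\Phi R\Phi S_0$. Moreover $S_0^*S_1=S_0^*L_2S_1=0$. It follows that
\begin{align*}
  hS_1+\Phi S_0&=0,\\
  hS_2+\Phi S_1+L_2S_0&=S_0B,\\
  hS_3+\Phi S_2+L_2S_1+L_3S_0&=S_1B+S_0B_1.\qedhere
\end{align*}
\end{proof}

The remainders need not lie in $\HH$. To repair this, fix $c$ with $\tilde H+c\ge\frac12\jap p^2$ for all $\alpha\ge1$, and put $\Theta=c(\tilde H+c)^{-1}$. This operator commutes with $\Pi$, and it extends to $H^{-1}\otimes\FF$ with $\|\Theta r\|\le2c\|\jap p^{-1}r\|$. If $\psi\in\EE_2^+$, then $\Theta\psi\in D(\tilde H)\cap D(\Pi^2)\subset D(L)$ and $L\Theta\psi=\Theta L\psi$. Applying $\Theta$ to \eqref{BO2} or \eqref{BO3} thus turns $O_-$ into $O$. Since $\psi-\Theta\psi=c^{-1}\Theta\tilde H\psi$ and $hS_0=0$, we also have, with the same uniformity,
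\begin{equation}\label{Theta}
  \Theta S'\eta=S_0\eta+O(\eps),\qquad\Theta S\eta=S_0\eta+O(\eps).
\end{equation}
Finally, if $t\mapsto\psi_t\in D(L)$ is differentiable in $\HH$, then differentiating $e^{iLt}\psi_t$ gives
\begin{equation}\label{Duh}
  \|e^{-iLt}\psi_0-\psi_t\|\le|t|\,\sup_s\|i\dot\psi_s-L\psi_s\|.
\end{equation}
We are now ready to prove \eqref{in:one}.

\begin{theorem}\label{thm:3}
There is a constant $C$ such that, for all $\alpha\ge1$ and $t\in\R$,
$$
  \big\|e^{-iHt}u_0-e^{-itH_{\rm free}}\big(\ph_0\otimes W^*e^{-itB/\alpha^2}\Omega\big)\big\|\le C\Big(\frac1\alpha+\frac{|t|}{\alpha^3}\Big).
$$
\end{theorem}

\begin{proof}
Let $\eta_t=e^{-i\eps^2tB}\Omega=e^{-i\eps^2tE_B}U\Gamma(e^{-i\eps^2t\omega})U^*\Omega$. By Lemma~\ref{lm:U}, $\eta_t$ is differentiable in $\DD_0$ and stays in a bounded subset of $\DD_2$ that is independent of $t$ and $\alpha$. By \eqref{BO2}, $\psi_t=\Theta S'\eta_t$ satisfies $i\dot\psi_t-L\psi_t=O(\eps^3)$. Now \eqref{Duh} and \eqref{Theta} give $\|e^{-iLt}S_0\Omega-S_0\eta_t\|\le C(\eps+|t|\eps^3)$, which is the assertion.
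\end{proof}

For longer times we must determine the resonant part of $B_1$. By an \emph{occupation vector} we mean a normalized vector proportional to $a_{j_1}^*\cdots a_{j_l}^*\Omega$. With the usual choice of phases these vectors form an orthonormal eigenbasis of $\dG(\omega)$. They lie in $\DD_\infty$ by Lemma~\ref{lm:K}.

\begin{lemma}\label{lm:res}
Let $\zeta$ be an occupation vector with $\dG(\omega)\zeta=E\zeta$. There is a vector $\zeta^\sharp\in\DD_\infty$ such that
$$
  U^*B_1U\zeta=-\frac1m\Pi_0\cdot\dG(\bar k)\zeta+\big(E-\dG(\omega)\big)\zeta^\sharp .
$$
\end{lemma}

\begin{proof}
\emph{Step 1: finitely many modes.} The functions $w_a:=w_{e_a}$ are real and bounded. Let $\tilde w_a=w_a-\sprod{\ph_0}{w_a\ph_0}$, $c_{abd}=\sprod{\ph_0}{\tilde w_aR\tilde w_bR\tilde w_d\ph_0}$, and
\begin{equation}\label{B1n}
  B_{1,n}=\sum_{a,b,d\le n}c_{abd}\,\phi_a\phi_b\phi_d-\frac1{2m}\sum_{a,b\le n}k_{ab}\cdot\big(\Pi_0a_a^*a_b+a_a^*a_b\Pi_0\big).
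\end{equation}
For every occupation vector $\zeta'$,
\begin{equation}\label{limit}
  \sprod{\zeta'}{U^*B_1U\zeta}=\lim_{n\to\infty}\sprod{\zeta'}{U_n^*B_{1,n}U_n\zeta}.
\end{equation}
Indeed, $U_n\zeta\to U\zeta$ and $U_n\zeta'\to U\zeta'$ in $\DD_1$ by Lemma~\ref{lm:U}. The first sum in \eqref{B1n} is $S_0^*\Phi_nR\Phi_nR\Phi_nS_0$, with $\Phi_n$ as in Lemma~\ref{lm:maps}(b), so it gives the first term of \eqref{def-B1} in the limit. For large $n$, the vectors $U_n\zeta$ and $U_n\zeta'$ lie in the Fock space over $\pi_n\hh$. Between them the second sum has the same matrix element as the second term of \eqref{def-B1}.

\emph{Step 2: a consequence of translation invariance.} Let $j\le3$. Then $\partial_jV=-\sqrt{2m}\,w_j$ and $\tilde w_j=w_j$. We have
$$
  \sprod{e_a}{e^{iyk}Ke^{-iyk}e_b}=4\sprod{\ph_y}{w_aR_yw_b\ph_y},\qquad\ph_y=e^{iyp}\ph_0,\quad R_y=e^{iyp}Re^{-iyp}.
$$
The $y_j$-derivatives of $\ph_y$ and $R_y$ at $y=0$ are
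$$
  -R(\partial_jV)\ph_0\qquad\text{and}\qquad-R(\partial_jV)R+R^2(\partial_jV)P_{\ph_0}+P_{\ph_0}(\partial_jV)R^2 .
$$
It follows that
$$
  i(\mu_b-\mu_a)\sprod{e_a}{k_je_b}=4\sqrt{2m}\,(c_{jab}+c_{ajb}+c_{abj}).
$$
The operators $\phi_a$ commute with each other. Hence the total coefficient of $\phi_j\phi_a\phi_b$ in the first sum of \eqref{B1n} vanishes whenever $j\le3$ and $\mu_a=\mu_b$.

\emph{Step 3: energy transfers.} Expand $U_n^*B_{1,n}U_n$ into monomials of degree three in the operators $a_j,a_j^*$, without reordering. Each monomial changes the eigenvalue of $\dG(\omega)$ by an amount $\Delta=\pm\omega_a\pm\omega_b\pm\omega_d$, so $|\Delta|\le3$. Let $l$ be the number of its factors with index $\ge4$. By \eqref{freq}:
\begin{itemize}
\item If $l=1$ or $l=3$, then $|\Delta|\ge2\omega_4-1>0$.
\item If $l=2$ and the two factors are both creators or both annihilators, then $|\Delta|>1$.
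\item If $l=2$ with factors $a_a^*$, $a_b$ and $\omega_a\ne\omega_b$, then the monomial annihilates $\zeta$ unless $b$ is one of the finitely many modes occupied in $\zeta$. The frequencies of these modes are isolated in the spectrum of $\omega$.
\end{itemize}
So there is $\kappa>0$, independent of $n$, such that every monomial that does not annihilate $\zeta$ has $\Delta=0$ or $|\Delta|\ge\kappa$. Moreover, $\Delta=0$ requires one index to be $\le3$ and the other two to have equal frequencies.

By Step 2, the first sum in \eqref{B1n} contributes nothing to $\Delta=0$. As for the second, recall that $k_{ab}=0$ for $a,b\le3$. The part of $\sum_{a,b\le n}k_{ab}U_n^*a_a^*a_bU_n$ with $\Delta=0$ is therefore
$$
  \sum_{4\le a,b\le n,\ \mu_a=\mu_b}k_{ab}\big(\cosh^2\theta_a\;a_a^*a_b+\sinh^2\theta_a\;a_aa_b^*\big)=\dG(\pi_n\bar k),
$$
where we used $k_{ab}=-k_{ba}$. This operator commutes with $\Pi_0$. In view of \eqref{limit}, the vector
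$$
  \xi=U^*B_1U\zeta+\frac1m\Pi_0\cdot\dG(\bar k)\zeta\in\DD_\infty
$$
lies in the spectral subspace where $\kappa\le|\dG(\omega)-E|\le3$. Choose $F\in C_0^\infty(\R)$ with $F(s)=(E-s)^{-1}$ for $\kappa\le|s-E|\le3$, and set $\zeta^\sharp=F(\dG(\omega))\xi$. By Lemma~\ref{lm:U}(c), $\zeta^\sharp\in\DD_\infty$.
\end{proof}

Let $\ZZ_n$ be the span of the occupation vectors with at most $n$ phonons, all of them in $\pi_n\hh$. This space is finite-dimensional and invariant under $\dG(\omega)$ and $\dG(\bar k)$.

\begin{prop}\label{finite}
For every $n$ there is a constant $C_n$ such that, for all $\eta\in U\ZZ_n$ with $\|\eta\|\le1$, all $\alpha\ge1$ and all $t\in\R$,
$$
  \big\|e^{-iHt}(\ph_0\otimes W^*\eta)-e^{-itH_{\rm free}}J\big(e^{-itB(\cdot)/\alpha^2}\eta\big)\big\|\le C_n\Big(\frac1\alpha+\frac{|t|}{\alpha^4}\Big).
$$
\end{prop}

\begin{proof}
Let $(\zeta_a)$ be the occupation basis of $\ZZ_n$, with $\dG(\omega)\zeta_a=E_a\zeta_a$, and let $\xi_a=U(\zeta_a+\eps\zeta_a^\sharp)$. By Lemma~\ref{lm:res},
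\begin{equation}\label{quasi}
  (B+\eps B_1)\xi_a=(E_B+E_a)\xi_a-\frac\eps m\Pi_0\cdot U\dG(\bar k)\zeta_a+\eps^2B_1U\zeta_a^\sharp .
\end{equation}
For $z\in\R^3$, let $\Lambda(z)$ be the Hermitian matrix of $\eps^2U^*B(\alpha z)U$ on $\ZZ_n$, that is,
\begin{equation}\label{Lambda}
  \Lambda_{ba}(z)=\eps^2(E_B+E_a)\delta_{ba}-\frac{\eps^3}m\,z\cdot\sprod{\zeta_b}{\dG(\bar k)\zeta_a}.
\end{equation}
Both $S\Pi_0U\zeta_b$ and $\Pi S\xi_b$ are equal to $S_0\Pi_0U\zeta_b+O(\eps)$. Hence \eqref{BO3} and \eqref{quasi} show that the vectors $\Psi_a=\Theta S\xi_a$ satisfy
$$
  L\Psi_a=\sum_b\Lambda_{ba}(\Pi)\Psi_b+r_a,\qquad\|r_a\|\le C_n\eps^4 .
$$
Now let
\begin{equation}\label{def-F}
  F_a(t,z)=\sprod{\zeta_a}{e^{-it\Lambda(z)}U^*\eta},\qquad\psi_t=\sum_aF_a(t,\Pi)\Psi_a .
\end{equation}
We have $|F_a|\le1$ and $i\partial_tF_b=\sum_a\Lambda_{ba}F_a$. Since $\Psi_a\in D(\Pi^2)$, the vector $\psi_t$ is differentiable. Since $L$ commutes with functions of $\Pi$,
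$$
  i\dot\psi_t-L\psi_t=-\sum_aF_a(t,\Pi)r_a=O(\eps^4)
$$
uniformly in $t$. On the other hand, \eqref{Theta}, \eqref{def-Pi} and \eqref{J-simple} give, again uniformly in $t$,
$$
  W^*\psi_t=\sum_aF_a(t,\eps P)(\ph_0\otimes W^*U\zeta_a)+O(\eps)=J\big(e^{-itB(\cdot)/\alpha^2}\eta\big)+O(\eps).
$$
The proposition follows from \eqref{Duh}.
\end{proof}

We come to the main result. It implies \eqref{in:two}.

\begin{theorem}\label{main}
Let $u_t$ be defined by \eqref{def-ut}. For every $\delta>0$ there is a constant $C_\delta$ such that, for all $\alpha\ge1$ and $t\in\R$,
$$
  \|e^{-iHt}u_0-u_t\|\le\delta+C_\delta\Big(\frac1\alpha+\frac{|t|}{\alpha^4}\Big).
$$
\end{theorem}

\begin{proof}
Let $\eta_n=U\mathbf 1(N\le n)U_n^*\Omega\in U\ZZ_n$. Then $\eta_n\to\Omega$ in $\DD_0$ by Lemma~\ref{lm:U}(a). Up to a phase,
$$
  Z_n(Q):=e^{-itB(Q)/\alpha^2}(\Omega-\eta_n)=U\Big(\Gamma(T)U^*\Omega-\mathbf 1(N\le n)\Gamma(T)U_n^*\Omega\Big),
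$$
where $T$ is a unitary operator that depends on $t,Q,\alpha$ and commutes with $K$. By Lemma~\ref{lm:U}, the vectors $Z_n(Q)$ lie in a bounded subset of $\DD_2$ that is independent of $n,t,Q,\alpha$. Since $\Gamma(T)$ commutes with $N$, we also have $\delta_n:=\sup_{t,Q,\alpha}\|(N+1)^2Z_n(Q)\|\to0$. Lemma~\ref{lm:J}(b) gives $\|JZ_n\|\le C(r^{3/2}\delta_n+r^{-1/2})$ for every $r>0$. By Proposition~\ref{finite},
$$
  \|e^{-iHt}u_0-u_t\|\le\|\Omega-\eta_n\|+C(r^{3/2}\delta_n+r^{-1/2})+C_n\Big(\frac1\alpha+\frac{|t|}{\alpha^4}\Big).
$$
It remains to choose first $r$ and then $n$ sufficiently large.
\end{proof}

\section{More general initial states and the spreading of the electron}\label{sec:gen}

In this section $\eta\in\FF$ is normalized and independent of $\alpha$, and $T_\alpha=o(\alpha^4)$. We consider
$$
  \psi_t=e^{-iHt}(\ph_0\otimes W^*\eta),\qquad\gamma_t=\Tr_\FF|\psi_t\rangle\langle\psi_t| .
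$$
The norm approximation carries over if the total momentum is restricted to its natural scale $\alpha$.

\begin{theorem}
If $\eta\in\DD_0$, then for every $r>0$,
$$
  \lim_{\alpha\to\infty}\ \sup_{|t|\le T_\alpha}\Big\|\mathbf 1(|P|\le r\alpha)\Big(\psi_t-e^{-itH_{\rm free}}J\big(e^{-itB(\cdot)/\alpha^2}\eta\big)\Big)\Big\|=0 .
$$
\end{theorem}

\begin{proof}
The vectors $\eta_n=U\mathbf 1(N\le n)\Gamma(\pi_n)U^*\eta\in U\ZZ_n$ converge to $\eta$ in $\DD_0$. We argue as for Theorem~\ref{main}. Only the first bound of Lemma~\ref{lm:J}(b) is needed, so no bound in $\DD_2$ is required.
\end{proof}

For the electron no restriction is necessary. Let $\nu_\eta$ be the joint distribution of the components of $\Pi_0/m$ in the state $\eta$. From $\sprod\Omega{e^{iy\Pi_0}\Omega}=e^{-my^2/4}$ we get $d\nu_\Omega=(m/\pi)^{3/2}e^{-my^2}dy$, so the next theorem contains \eqref{in:three}.

\begin{theorem}\label{spread}
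For every normalized $\eta\in\FF$,
$$
  \lim_{\alpha\to\infty}\ \sup_{|t|\le T_\alpha}\Tr\Big|\gamma_t-\int\big|\ph_0(\cdot-ty/\alpha^3)\big\rangle\big\langle\ph_0(\cdot-ty/\alpha^3)\big|\,d\nu_\eta(y)\Big|=0 .
$$
\end{theorem}

\begin{proof}
Both density matrices are Lipschitz functions of $\eta$ in trace norm, with constant $2$. We may therefore assume that $\eta\in U\ZZ_n$ for some $n$. Let $s=t/(m\alpha^4)$. Below, $o(1)$ refers to $\alpha\to\infty$, uniformly in $|t|\le T_\alpha$. In particular, $s=o(1)$.

By Proposition~\ref{finite}, and with the notation \eqref{def-F},
$$
  \psi_t':=e^{itH_{\rm free}}\psi_t=\sum_aF_a(t,\eps P)(\ph_0\otimes W^*U\zeta_a)+o(1).
$$
By \eqref{Lambda}, the function $Q\mapsto F_a(t,\eps Q)$ has a Lipschitz constant at most $C_n|s|$. The operators $p$ and $P_f$ commute, so replacing $P$ by $P_f$ causes an error at most $C_n|s|\,\|\nabla\ph_0\|$. Hence
\begin{equation}\label{product}
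  \psi_t'=\ph_0\otimes\xi_t+o(1)\qquad\text{for some }\xi_t\in\FF .
\end{equation}

Let $\mathcal O$ be an operator on $L^2(\R^3)$ with $\|\mathcal O\|\le1$, and let $g(y)=\sprod{\ph_0(\cdot-y)}{\mathcal O\ph_0(\cdot-y)}$. Then $|g|\le1$, and $g$ has a Lipschitz constant at most $2\|\nabla\ph_0\|$. We have
$$
  e^{-isP^2/2}=e^{-isP_f^2/2}\,e^{-isp\cdot P_f}\,e^{-isp^2/2}.
$$
The first factor commutes with $\mathcal O$, and the last changes $\ph_0$ by $O(s)$. Using \eqref{product} twice, and the Lipschitz bound on $g$, we obtain
$$
  \Tr(\mathcal O\gamma_t)=\sprod{\xi_t}{g(sP_f)\xi_t}+o(1)=\sprod{\psi_t'}{g(sP)\psi_t'}+o(1)=\sprod{\psi_0}{g(sP)\psi_0}+o(1),
$$
uniformly in $\mathcal O$. The last step is conservation of momentum. By Lemma~\ref{lm:J}(a), the distribution of $P/(m\alpha)$ in $\psi_0$ converges to $\nu_\eta$ in total variation. Thus $\Tr(\mathcal O\gamma_t)=\int g(ty/\alpha^3)\,d\nu_\eta(y)+o(1)$, uniformly in $\mathcal O$.
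\end{proof}

The following consequence limits every approximation by product states, including the Dirac--Frenkel approximation of \cite{Gri} and its refinement in \cite{Mit}.

\begin{corollary}
Let $\eta=\Omega$, let $t=t_\alpha=o(\alpha^4)$, and let
$$
  \varrho_\alpha=\sup_{\|\ph\|=\|\xi\|=1}\big|\sprod{\ph\otimes\xi}{e^{-iHt}u_0}\big| .
$$
If $t/\alpha^3\to0$, then $\gamma_t\to P_{\ph_0}$ in trace norm. If $\liminf|t|/\alpha^3>0$, then $\limsup\varrho_\alpha<1$. If $|t|/\alpha^3\to\infty$, then $\varrho_\alpha\to0$.
\end{corollary}

\begin{proof}
The first claim is immediate from Theorem~\ref{spread}. With $\tau=t/\alpha^3$, the same theorem gives
$$
  \varrho_\alpha^4=\|\gamma_t\|^2\le\Tr\gamma_t^2=\iint\sprod{\ph_0(\cdot-\tau y)}{\ph_0(\cdot-\tau y')}^2\,d\nu_\Omega(y)\,d\nu_\Omega(y')+o(1).
$$
The integral is continuous in $\tau$, smaller than $1$ for $\tau\neq0$, and tends to $0$ as $|\tau|\to\infty$.
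\end{proof}

\appendix
\section{Technical tools}

We shall use the following principle. The space $\EE_j^\pm$ consists of those $\psi$ for which $y\mapsto e^{iyP}\psi$ is of class $C^j$ in $\EE_0^\pm$. The same holds for $\DD_j$, with $P_f$ in place of $P$. Let $T$ be a continuous operator between two of the spaces $\DD_0,\EE_0^\pm$, and call $T_y=e^{iyP}Te^{-iyP}$ its translates. Suppose that they are of class $C^j$, in the sense that for every $n$ there is $n'$ such that $(N+1)^nT_y(N+1)^{-n'}$ is $C^j$ in operator norm, with the appropriate weights $\jap p^{\pm1}$. Then Leibniz' rule, applied to $e^{iyP}T\psi=T_ye^{iyP}\psi$, shows that $T$ is continuous between the corresponding spaces with index $j$. The bounds depend only on those for the derivatives of $T_y$.

\begin{lemma}\label{lm:maps}
(a) For every $j$ the following maps are continuous:
$$
  S_0:\DD_j\to\EE_j^+,\qquad S_0^*:\EE_j^-\to\DD_j,\qquad R:\EE_j^-\to\EE_j^+,\qquad h,\Phi:\EE_j^+\to\EE_j^- .
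$$
The operators $N$ and $\Pi_0$ are continuous on $\DD_j$ and on $\EE_j^\pm$.

(b) The operators $\Phi_n=\sum_{a\le n}\tilde w_a\phi_a$, where $\tilde w_a(x)=\sprod{e_a}{G_x-f}$, are equicontinuous from $\EE_0^+$ to $\EE_0^-$ and converge strongly to $\Phi$. Moreover, $S_0^*\Phi R\Phi S_0=\frac14\sum_a\mu_a\phi_a^2$ on $\DD_0$. In particular, $B$ is continuous on every $\DD_j$.
\end{lemma}

\begin{proof}
By \eqref{Cv}, the map $\mathsf G:\chi\mapsto\jap p^{-1}\big(G_x(k)-f(k)\big)\chi$ is bounded from $L^2(\R^3)$ to $L^2(\R^3)\otimes\hh$; this is the observation of Frank and Schlein \cite{FS}. We have
\begin{equation}\label{sandwich}
  \jap p^{-1}\Phi\jap p^{-1}=a^*(\mathsf G)\jap p^{-1}+\jap p^{-1}a(\mathsf G),
\end{equation}
and both $a(\mathsf G)$ and $a^*(\mathsf G)$ are bounded by $\|\mathsf G\|(N+1)^{1/2}$. This proves (a) for $\Phi$ and $j=0$. The other claims for $j=0$ are standard. Translation leaves $p$, $N$ and $\phi(G)$ unchanged, and it replaces $\ph_0,V,f$ by $\ph_0(\cdot+y)$, $V(\cdot+y)$, $e^{iyk}f$. All the operators in (a) therefore have smooth translates, which gives (a) for every $j$.

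The operator $\Phi_n$ is obtained by replacing $\mathsf G$ with $(1\otimes\pi_n)\mathsf G$ in \eqref{sandwich}. These maps are uniformly bounded, and they and their adjoints converge strongly. This gives the convergence of $\Phi_n$. Finally,
\[
  S_0^*\Phi_nR\Phi_nS_0=\sum_{a,b\le n}\sprod{Ae_a}{RAe_b}\phi_a\phi_b=\frac14\sum_{a\le n}\mu_a\phi_a^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:U}
(a) The operators $U$ and $U^*$ are continuous on every $\DD_j$. For $\zeta\in\DD_2$ we have $U_n\zeta\to U\zeta$ and $U_n^*\zeta\to U^*\zeta$ in $\DD_1$.

(b) The vectors $\Gamma(T)U^*\Omega$ and $\Gamma(T)U_n^*\Omega$, where $n$ is arbitrary and $T$ is any unitary operator commuting with $K$, form a bounded subset of $\DD_2$.

(c) If $F\in C_0^\infty(\R)$, then $F(\dG(\omega))\DD_\infty\subset\DD_\infty$.
\end{lemma}

\begin{proof}
For symmetric $b\in L^2(\R^6)$ let $Y(b)=\frac12\iint b(k,l)a^*(k)a^*(l)\,dkdl-{\rm h.c.}$ We recall the standard bounds
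\begin{align*}
  \|(N+1)^nY(b)\eta\|&\le C_n\|b\|\,\|(N+1)^{n+1}\eta\|,\\
  \|(N+1)^ne^{Y(b)}\eta\|&\le e^{C_n\|b\|}\|(N+1)^n\eta\| .
\end{align*}
Iterating the formula
\begin{equation}\label{Duh-Y}
  e^{Y(b)}-e^{Y(b')}=\int_0^1e^{sY(b)}\,Y(b-b')\,e^{(1-s)Y(b')}\,ds
\end{equation}
shows that $e^{Y(b)}$ depends smoothly on $b$ as an operator on $\DD_0$. Each derivative costs one power of $N+1$ and is bounded for $b$ in bounded sets. The translates of $e^{Y(b)}$ are $e^{Y(b_y)}$, with $b_y=e^{iy(k+l)}b$. Hence $e^{Y(b)}$ is continuous on $\DD_j$, with bounds that depend only on $\|\jap{k+l}^jb\|$.

We have $U=e^{Y(b)}$ with $b=\sum_{a\ge4}\theta_ae_a\otimes e_a$. That is, $b(k,-l)$ is the kernel of
$$
  \theta=-\tfrac14\log(1-K_\perp),\qquad K_\perp=K-\pi_3 .
$$
Since $\|K_\perp\|<1$, the power series of the logarithm and Lemma~\ref{lm:K} show that $e^{iyk}\theta e^{-iyk}$ is smooth in Hilbert--Schmidt norm. Equivalently, $b_y$ is smooth in $L^2$. This proves the first claim in (a).

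Let $T$ be unitary and commute with $K$, and let $b^{T,n}=\sum_{4\le a\le n}\theta_a\,Te_a\otimes Te_a$ for $n\le\infty$. Since $\theta_aTe_a=\theta Te_a$, and since $\theta$ is the product of $K$ and a bounded operator,
$$
  \|(\jap k^2\otimes1)b^{T,n}\|^2=\sum_{4\le a\le n}\|\jap k^2\theta Te_a\|^2\le\|\jap k^2\theta\|_{\rm HS}^2<\infty
$$
by Lemma~\ref{lm:K}. By symmetry, $\|\jap{k+l}^2b^{T,n}\|$ is bounded uniformly in $T$ and $n$. As $\Gamma(T)U_n^*\Omega=e^{-Y(b^{T,n})}\Omega$, this proves (b). For $T=1$ it shows that $U_n\zeta$ and $U_n^*\zeta$ are bounded in $\DD_2$. They converge in $\DD_0$ by \eqref{Duh-Y}, and hence in $\DD_1$ by interpolation.

For (c), write $\omega=(1-K_\perp)^{1/2}-\pi_3$. As above, $\omega_y=e^{iyk}\omega e^{-iyk}$ is smooth in norm. By Duhamel's formula, the $y$-derivatives of order $j$ of $e^{i\tau\dG(\omega_y)}$ are bounded by $C_j(1+|\tau|)^j(N+1)^j$. So the bounds for $e^{i\tau\dG(\omega)}$ on $\DD_j$ grow polynomially in $\tau$, and (c) follows by Fourier inversion.
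\end{proof}

\begin{lemma}\label{lm:J}
(a) Let $\eta\in\DD_0$ be normalized. As $\alpha\to\infty$, the distribution of $P/\alpha$ in $\ph_0\otimes W^*\eta$ converges in total variation to the distribution of $\Pi_0$ in $\eta$.

(b) There is a constant $C$ such that, for all continuous $Z:\R^3\to\FF$, all $r>0$ and all $\alpha\ge1$,
\begin{align*}
  \|\mathbf 1(|P|\le r\alpha)JZ\|&\le Cr^{3/2}\sup_Q\|(N+1)^2Z(Q)\|,\\
  \|\mathbf 1(|P|>r\alpha)JZ\|&\le Cr^{-1/2}\sup_Q\|(N+1)^3\jap{P_f}^2Z(Q)\| .
\end{align*}
\end{lemma}

\begin{proof}
Let $\chi$ be a Schwartz function. Since $\sprod f{e^{iyk}f}$ is real, the Weyl relations show that the characteristic function of $P/\alpha$ in $\chi\otimes W^*\eta$ is
$$
  \Xi_\alpha(y)=\sprod\chi{e^{iyp/\alpha}\chi}\,\sprod\eta{W(g_y)e^{iyP_f/\alpha}\eta},\qquad g_y=\alpha(1-e^{iyk/\alpha})f .
$$
The first factor is bounded by $C_\chi(1+|y|/\alpha)^{-4}$. The function $z\mapsto\|(1-e^{izk})f\|$ is continuous and positive for $z\ne0$. It behaves like $\sqrt{m/2}\,|z|$ near $0$ and tends to $\sqrt2\|f\|$ at infinity. Hence $\|g_y\|\ge c\min\{|y|,\alpha\}$ with some $c>0$. Applying the identity $[\phi(g/\|g\|),W(g)]=2\|g\|W(g)$ four times, we bound the second factor by $C(1+\|g_y\|)^{-4}\|(N+1)^2\eta\|^2$. Altogether,
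\begin{equation}\label{char}
  |\Xi_\alpha(y)|\le C_\chi(1+|y|)^{-4}\|(N+1)^2\eta\|^2 .
\end{equation}

For (a), take $\chi=\ph_0$. Since $g_y\to-i(y\cdot k)f$, we have $\Xi_\alpha(y)\to\sprod\eta{e^{iy\Pi_0}\eta}$ pointwise, and in $L^1$ by \eqref{char}. The probability densities therefore converge uniformly, and in $L^1$ by Scheff\'e's lemma.

For (b), note that the density of $P/\alpha$ at $z$ is the continuous function $(\alpha/2\pi)^3\|\hat\chi(\alpha z-P_f)W^*\eta\|^2$. Fourier inversion and \eqref{char} give
\begin{equation}\label{fiber}
  \|\hat\chi(Q-P_f)W^*\eta\|\le C_\chi\alpha^{-3/2}\|(N+1)^2\eta\|\qquad\text{for all }Q\in\R^3 .
\end{equation}
Furthermore,
$$
  \frac{Q_j}\alpha\,\hat\chi(Q-P_f)W^*\eta=\eps\,\widehat{p_j\chi}(Q-P_f)W^*\eta+\hat\chi(Q-P_f)W^*(\Pi_{0,j}+\eps P_{f,j})\eta .
$$
Using this identity twice, and then \eqref{fiber}, we obtain
\begin{equation}\label{fiber2}
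  \|\hat\ph_0(Q-P_f)W^*\eta\|\le C\alpha^{-3/2}\,\frac{\alpha^2}{Q^2}\,\|(N+1)^3\jap{P_f}^2\eta\| .
\end{equation}
Now set $\eta=Z(Q)$, and integrate the square of \eqref{fiber} over $|Q|\le r\alpha$ and that of \eqref{fiber2} over $|Q|>r\alpha$.
\end{proof}

\end{document}
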